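# The large mass limit of SU(2) Yang–Mills–Higgs critical points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the large mass limit of SU(2) Yang–Mills–Higgs critical points with bounded rescaled energy, in every dimension $n\ge4$. The energy splits into a rectifiable $(n-3)$-varifold $V$, an $(n-4)$-varifold $W$ and the density of a harmonic two-form, and $\delta V+\delta W=0$. The varifold $V$ is stationary when $n=4$ or when the energy is equipartitioned. On a closed manifold, equipartition holds for most parameters along any branch of solutions. In general $W$ cannot be removed: we construct energy minimizers on flat space, including $G_2$ and Calabi–Yau monopoles, that concentrate on non-minimal submanifolds. This answers three questions of Parise, Pigati and Stern in the negative, and gives corrected versions of the convergence and integrality theorems they proposed.

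## 1. Introduction

Let $(M^n,g)$, $n\ge4$, be a Riemannian manifold without boundary, not necessarily complete. Let $A$ be an SU(2) connection with curvature $F$, and let $\Phi$ be an adjoint Higgs field. We use the norm $|X|^2=-\frac12\operatorname{tr}X^2$ and the energy density $e_\varepsilon=e^\Phi+e^F+e^P$, where
$$e^\Phi=\varepsilon^{-1}|d_A\Phi|^2,\qquad e^F=\varepsilon|F|^2,\qquad e^P=\frac{\lambda_\varepsilon}{2\varepsilon^3}(1-|\Phi|^2)^2,\qquad 0\le\lambda_\varepsilon\le\bar\lambda .$$
The main case is $\lambda_\varepsilon=0$. Critical points solve
$$d_A^*d_A\Phi=\lambda_\varepsilon\varepsilon^{-2}(1-|\Phi|^2)\Phi,\qquad d_A^*F=-\varepsilon^{-2}[\Phi,d_A\Phi].\tag{1}$$
We consider sequences of smooth solutions, with $\varepsilon\to0$, such that on every compact set $K$
$$|\Phi_\varepsilon|\le1,\qquad \int_Ke_\varepsilon=O(1),\qquad\int_K(1-|\Phi_\varepsilon|)^2=o(\varepsilon).\tag{H}$$
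This is the setting of [PPS]. If $M$ is closed and $\lambda_\varepsilon/\varepsilon^2\to\infty$, as in [Ba], the energy bound implies the other two conditions.

### Previous results

Critical points of the Allen–Cahn and abelian Higgs energies converge to stationary varifolds of codimension one and two, respectively [HT, PS]. In codimension three the following was known.

- Parise, Pigati and Stern [PPS] proved $\Gamma$-convergence to $(n-3)$-dimensional area.
- Badran [Ba] constructed solutions concentrating on prescribed nondegenerate minimal submanifolds.
- Li [Li1] proved convergence to calibrated cycles for $G_2$ and Calabi–Yau monopoles on asymptotically conical manifolds with fixed topological data. Refinements are in [FO, Li2]. These results use the first-order equations.

To my knowledge, no convergence theorem for general critical points was known for any $n\ge4$. There is no Modica-type inequality, and the monotonicity formula only has codimension four. The following questions appear in [PPS], with the arXiv numbering.

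- **Question 1.9.** Is the limit of the energy the weight of a stationary rectifiable $(n-3)$-varifold, plus $|h|^2$ for a harmonic two-form $h$?
- **Question 1.10.** If so, and the Morse index is bounded, is that varifold $4\pi$ times an integral one?
- **Question 1.7.** For $G_2$ and Calabi–Yau monopoles satisfying these local bounds, is the charge current $\lim\frac1{2\pi}\langle d_A\Phi\wedge F\rangle$ always calibrated?

### New results

**Theorem 1.** *Assume* (H). *Along a subsequence, there are a closed and coclosed two-form $h$, a rectifiable $(n-3)$-varifold $V$ and an $(n-4)$-varifold $W$ such that:*

1. *As Radon measures,*
$$e_\varepsilon\rightharpoonup\|V\|+\|W\|+|h|^2,\qquad 2e^\Phi+4e^P\rightharpoonup\|V\|.$$
2. *The first variations satisfy $\delta V+\delta W=0$.*
3. *If $W=0$, then $V$ is stationary and has density at least $c(n,\bar\lambda)>0$.*
4. *If $W=0$, $\lambda_\varepsilon\to0$ and the Morse indices are bounded, then $V/4\pi$ is integral.*

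In particular, the discrepancy has a sign in the limit:
$$\xi_\varepsilon:=e^F-e^\Phi-3e^P\ \rightharpoonup\ \|W\|+|h|^2\ \ge0.\tag{2}$$

**Corollary 2.**

(a) *If $n=4$, then $V$ is always stationary.*

(b) *Suppose that $\xi_\varepsilon\rightharpoonup0$, or that $M$ is closed and $\limsup\int_M\xi_\varepsilon\le0$. Then $e_\varepsilon\rightharpoonup\|V\|$ and $V$ is stationary.*

(c) *Let $M$ be closed and $\lambda_\varepsilon=\lambda_0\varepsilon^a$, with $\lambda_0>0$ and $0\le a<2$. Let $(\Phi_\varepsilon,A_\varepsilon)_{0<\varepsilon\le\varepsilon_0}$ be a $C^1$ family of solutions with bounded energy. Then $\int_M\xi_\varepsilon\to0$ as $\varepsilon\to0$ outside a set of logarithmic density zero, so* (b) *applies.*

The next theorem shows that the varifold $W$ does occur.

**Theorem 3.** *On the Euclidean unit ball, with $\lambda_\varepsilon=0$, there are sequences of smooth solutions with each of the following behaviours. All of them satisfy* (H) *with $\int(1-|\Phi_\varepsilon|)^2=O(\varepsilon^2)$, and all minimize energy under compactly supported perturbations.*

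(a) *Let $n\ge5$ and let $u$ be harmonic on $\mathbb R^2$. Put $b=\sqrt{1+|\nabla u|^2}$ and*
$$\Gamma=\{0\}\times\operatorname{graph}u\times\mathbb R^{n-5}\subset\mathbb R^2\times\mathbb R^3\times\mathbb R^{n-5}.$$
*Then $e_\varepsilon\rightharpoonup4\pi b\,\mathcal H^{n-3}\llcorner\Gamma$ and $\|V\|=4\pi b^{-1}\mathcal H^{n-3}\llcorner\Gamma$, and the charge current is $\pm[\![\Gamma]\!]$. For $n=6$ and $n=7$ the solutions are Calabi–Yau and $G_2$ monopoles, respectively.*

(b) *Let $n\ge5$ and let $\varsigma$ be any finite measure on $\mathbb R^4$. Then $e_\varepsilon\rightharpoonup\varsigma\otimes\mathcal L^{n-4}$, $V=0$, and $\int(1-|\Phi_\varepsilon|)^2\le e^{-1/\varepsilon}$.*

(c) *Let $n\ge4$ and let $b\ge1$ be any constant. Then $e_\varepsilon\rightharpoonup4\pi b\,\mathcal H^{n-3}\llcorner\mathbb R^{n-3}$.*

The graph of $u=x_1^2-x_2^2$ is not minimal, so (a) answers Questions 1.9 and 1.7 negatively. By (b), the limiting energy need not even be rectifiable. Part (c) answers Question 1.10 negatively. For $n=4$ we do not decide whether $\|V\|+\|W\|$, and not only $\|V\|$, is always the weight of a stationary varifold.

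### Method

We use no codimension-three monotonicity formula. Section 3 shows that, after subtracting $h$, almost all the energy lies in balls whose radii satisfy $\sum r_i^{n-3}\lesssim$ energy. Section 4 constructs a contraction that collapses these balls to dimension $n-4$. It is close to the identity when the energy is small. Testing the stress tensor with this map replaces the usual clearing-out lemma.

Treating the stress tensor as a generalized varifold goes back to Ambrosio and Soner [AS]. Serre [Se] used Brenier maps to estimate positive divergence-free tensors, but ours is indefinite. Concentration of indefinite tensors is studied by different methods in [GR]. Gáspár [Ga] obtains contractions collapsing Lebesgue null sets from proximal maps.

## 2. Preliminaries

Put $k=n-3$ and
$$w=1-|\Phi|^2,\qquad q=e^\Phi+e^F,\qquad q^\perp=\varepsilon^{-1}|[\Phi,d_A\Phi]|^2+\varepsilon|[\Phi,F]|^2,\qquad\nu_\varepsilon=2e^\Phi+4e^P.$$
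Write $\mu_\varepsilon=e_\varepsilon\,d\mathrm{vol}$ and $\Delta=\operatorname{div}\operatorname{grad}$. For a matrix, $\|X\|$ is the operator norm and $\|X\|_1$ is the sum of the singular values. Thus $\operatorname{tr}(XY)\le\|X\|\,\|Y\|_1$ and $\|Y\|_1=\max_{J\in O(n)}\operatorname{tr}(YJ)$.

Local estimates are made in balls $B_r=B_r(x_0)$ with $r\le5\rho$. Here $\rho$ is so small that $\rho^{-2}g$ is $C^5$-close to the Euclidean metric in normal coordinates. In Sections 2–6, constants $C$ depend only on $n$ and $\bar\lambda$, and $\varepsilon$ is small depending on all other parameters.

**Stress tensor.** The tensor
$$T_\varepsilon(X,Y)=e_\varepsilon g(X,Y)-2\varepsilon^{-1}\langle\nabla_X\Phi,\nabla_Y\Phi\rangle-2\varepsilon\langle\iota_XF,\iota_YF\rangle$$
is divergence free by (1). For a unit vector $X$ we have $0\le\varepsilon^{-1}|\nabla_X\Phi|^2+\varepsilon|\iota_XF|^2\le e_\varepsilon$. Hence
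$$\|T_\varepsilon\|\le e_\varepsilon,\qquad\operatorname{tr}T_\varepsilon=(k-1)e_\varepsilon+\nu_\varepsilon.\tag{3}$$
Testing with radial vector fields gives the usual almost monotonicity of $r^{4-n}\mu_\varepsilon(B_r(x))$.

**Bochner formulas.** The first equation in (1) gives
$$-\Delta w+2\lambda_\varepsilon\varepsilon^{-2}|\Phi|^2w=2\varepsilon e^\Phi.\tag{4}$$
For $\varepsilon=1$, the Weitzenböck formulas for $U=(d_A\Phi,F)$ read
$$-\nabla^*\nabla U=-[\Phi,[\Phi,U]]+U*U+\mathrm{Rm}*U+\lambda\big(2\langle\Phi,d_A\Phi\rangle\Phi-w\,d_A\Phi,\ 0\big),$$
where $*$ denotes a universal bilinear expression; compare [JT]. Pairing with $U$ and rescaling gives
$$\tfrac12\varepsilon^2\Delta q\ge q^\perp-C\big(\sqrt{\varepsilon^3q}+w+\varepsilon\big)q.\tag{5}$$
The standard small-energy regularity argument [Na] uses only such a Bochner inequality and monotonicity. It gives $\eta_0(n,\bar\lambda)>0$ such that, for $r\le\varepsilon$,
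$$\mu_\varepsilon(B_r(x))\le\eta_0\varepsilon r^{n-4}\quad\Longrightarrow\quad\sup_{B_{r/2}(x)}q\le Cr^{-n}\mu_\varepsilon(B_r(x)).\tag{6}$$

**The harmonic part.** The real two-forms $h_\varepsilon=\sqrt\varepsilon\langle\Phi,F\rangle$ are bounded in $L^2_{\rm loc}$. Since $d_AF=0$ and $\langle\Phi,d_A^*F\rangle=0$,
$$|(d+d^*)h_\varepsilon|\le C\sqrt\varepsilon\,|d_A\Phi||F|\le C\sqrt\varepsilon\,q.\tag{7}$$
By ellipticity, a subsequence converges strongly in $L^1_{\rm loc}$ to a smooth closed and coclosed form $h$.

Set $\tilde F=\sqrt\varepsilon F-h\Phi$. Define $\tilde e_\varepsilon$ and $S_\varepsilon$ by replacing $\sqrt\varepsilon F$ with $\tilde F$ in $e_\varepsilon$ and $T_\varepsilon$. The same algebra as in (3) gives
$$\|S_\varepsilon\|\le\tilde e_\varepsilon,\qquad\operatorname{tr}S_\varepsilon=(k-1)\tilde e_\varepsilon+\nu_\varepsilon.$$
Both $w$ and $\langle\Phi,\tilde F\rangle=h_\varepsilon-h+wh$ tend to zero in $L^1_{\rm loc}$. Expanding the squares therefore gives
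$$e_\varepsilon-\tilde e_\varepsilon\to|h|^2,\qquad T_\varepsilon-S_\varepsilon\to T_h\qquad\text{strongly in }L^1_{\rm loc},\tag{8}$$
where $T_h=|h|^2g-2\langle\iota_\cdot h,\iota_\cdot h\rangle$ is divergence free.

Pass to weak limits $\mu,\sigma,\nu,S$ of $e_\varepsilon,\tilde e_\varepsilon,\nu_\varepsilon,S_\varepsilon$. Then $\mu=\sigma+|h|^2$ and $\operatorname{div}S=0$. We can write $S=K\sigma$ and $\nu=\beta\sigma$, where $K$ is symmetric and
$$\|K\|\le1,\qquad\operatorname{tr}K=k-1+\beta,\qquad\beta\ge0.\tag{9}$$

## 3. Points of low density carry little energy

For $\eta>0$, define
$$G_\varepsilon=\big\{x\in B_{2\rho}:\ \mu_\varepsilon(B_r(x))\le\eta\,r^k(r/\varepsilon)^{1/2}\text{ for all }r\in[\varepsilon,\rho]\big\},\qquad Z_\varepsilon=B_{2\rho}\setminus G_\varepsilon.$$

**Proposition 4.** *There is $\eta_1(n,\bar\lambda)\in(0,1)$ such that, for $\eta\le\eta_1$,*
$$\limsup_{\varepsilon\to0}\int_{G_\varepsilon}\tilde e_\varepsilon\le C\eta^{1/n}\mu(B_{4\rho}).$$

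*Proof.* **Step 1: pointwise bounds.** Let $R=\eta^{-1/(2n)}$, $x\in G_\varepsilon$ and $y\in B_{R\varepsilon}(x)$. For $\varepsilon\le r\le\rho/2$, the inclusion $B_r(y)\subset B_{r+R\varepsilon}(x)$ gives
$$\mu_\varepsilon(B_r(y))\le C\sqrt\eta\,r^k(r/\varepsilon)^{1/2}.$$
By (6), $\varepsilon^3q\le C\sqrt\eta$ on $B_{\varepsilon/2}(y)$. Writing $Q_r(y)=\int_{B_r(y)}q$, we obtain for all $r\le\rho/2$
$$\varepsilon r^{2-n}Q_r(y)\le C\sqrt\eta\,\gamma(r),\qquad\gamma(r)=\min\{(r/\varepsilon)^2,(\varepsilon/r)^{1/2}\}.\tag{10}$$
Below, sums over $r$ run over $r=2^{-i}\rho$ with $i\ge1$. Both $\sum\gamma(r)$ and $\sum\gamma(r)^{1/2}$ are bounded by absolute constants.

By (4) and the Green representation,
$$w(y)\le C\rho^{-n}\int_{B_{\rho/2}(y)}w+C\sum_r\varepsilon r^{2-n}Q_r(y).\tag{11}$$
The first term tends to zero. Hence $w(y)<\tau:=C\sqrt\eta$, and we choose $\eta_1$ so that $\tau\le\frac12$.

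The identity $|\Phi|^2|X|^2=\langle\Phi,X\rangle^2+\frac14|[\Phi,X]|^2$ now shows that on $G_\varepsilon$
$$\tilde e_\varepsilon\le q^\perp+\big(\varepsilon^{-1}|dw|^2+e^P\big)+4|h_\varepsilon-h|^2+4w^2|h|^2.$$
The last term tends to zero in $L^1$. We estimate the other three.

**Step 2: the transverse part.** Integrate (5) against a cutoff function on $B_{R\varepsilon}(x)$ and use Step 1:
$$\int_{B_{R\varepsilon/2}(x)}q^\perp\le C(R^{-2}+\eta^{1/4})\,\mu_\varepsilon(B_{R\varepsilon}(x)).$$
Summing over a maximal $R\varepsilon/2$-separated subset of $G_\varepsilon$ gives $\int_{G_\varepsilon}q^\perp\le C\eta^{1/n}\mu_\varepsilon(B_{3\rho})$.

**Step 3: the length of $\Phi$.** Let $\psi$ be a cutoff equal to one on $B_{2\rho}$ and supported in $B_{3\rho}$. Testing (4) with $\varepsilon^{-1}\psi\min(w,\tau)$ gives
$$\int_{\{w<\tau\}}\psi\big(\varepsilon^{-1}|dw|^2+e^P\big)\le2\tau\mu_\varepsilon(B_{3\rho})+\varepsilon^{-1}\int w|dw||d\psi|.$$
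The last term tends to zero, because $\|w\|_{L^2}=o(\sqrt\varepsilon)$ and $\|dw\|_{L^2}=O(\sqrt\varepsilon)$ by (H).

**Step 4: the longitudinal curvature.** The fundamental solution of $d+d^*$ is $O(\operatorname{dist}^{1-n})$. So (7) gives, for $x\in B_{2\rho}$,
$$|h_\varepsilon-h|(x)\le C\rho^{-n}\|h_\varepsilon-h\|_{L^1(B_{3\rho})}+C\sum_r\sqrt\varepsilon\,r^{1-n}Q_r(x).$$
The first term tends to zero. By (10) and Fubini's theorem,
$$\int_{G_\varepsilon}\varepsilon r^{2-2n}Q_r^2\le C\sqrt\eta\,\gamma(r)\,r^{-n}\int_{B_{2\rho}}Q_r\le C\sqrt\eta\,\gamma(r)\,\mu_\varepsilon(B_{3\rho}).$$
Minkowski's inequality yields $\int_{G_\varepsilon}|h_\varepsilon-h|^2\le C\sqrt\eta\,\mu_\varepsilon(B_{3\rho})+o(1)$. Adding the three estimates proves the proposition. ∎

## 4. A collapsing lemma

**Lemma 5.** *Let $1\le k\le n$ and $L>0$. Let $B(x_i,r_i)$ be finitely many balls in $\mathbb R^n$, and put $\delta=(\sum r_i^k)^{1/k}$. There is a smooth $1$-Lipschitz map $f:\mathbb R^n\to\mathbb R^n$ such that*
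$$\sup|f-\mathrm{id}|\le C(n)L\delta,\qquad\|Df\|_1\le k-1+ne^{-L}\quad\text{on }\bigcup_iB(x_i,r_i).$$

*Proof.* We first construct a smooth convex function $u$ with $|\nabla u|\le C\delta$ and
$$\operatorname{tr}_\Pi D^2u\ge k\quad\text{on }\bigcup_iB(x_i,2r_i),\text{ for every }k\text{-plane }\Pi.\tag{12}$$

Let $\pi_I$ be the projection onto a coordinate $k$-plane, and let $U_I=\pi_I(\bigcup_iB(x_i,3r_i))$. This set has the volume of a centred $k$-ball of radius at most $3\delta$. By the theorems of Brenier and McCann [Vi, Theorems 2.12 and 4.8], there is a convex $3\delta$-Lipschitz function on $\mathbb R^k$ whose gradient transports $U_I$ onto that ball. Its Alexandrov Hessian has determinant one almost everywhere on $U_I$.

Let $u_I$ be a mollification of this function at a scale less than $\min r_i$. The distributional Hessian dominates the Alexandrov Hessian, and $\det^{1/k}$ is concave. Hence $\det D^2u_I\ge1$ on $\pi_I(\bigcup_iB(x_i,2r_i))$.

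Put $u=\sum_Iu_I\circ\pi_I$, and let $j_I\in[0,1]$ be the Jacobian of $\pi_I|_\Pi$. The arithmetic–geometric mean inequality and the Cauchy–Binet formula give
$$\operatorname{tr}_\Pi D^2u\ge k\sum_Ij_I^{2/k}\ge k\sum_Ij_I^2=k.$$
This proves (12).

Choose an integer $N$ such that $t=L/N$ satisfies $C\delta t\le\min r_i$. Let $f_1$ be the time-$t$ flow of $-\nabla u$. It moves points by at most $C\delta t$, and it is $1$-Lipschitz because $u$ is convex. A trajectory starting in $B(x_i,r_i)$ stays in $B(x_i,2r_i)$. Along it, a transported simple $k$-vector $\xi$, spanning a plane $\Pi$, satisfies
$$\tfrac d{dt}\log|\xi|=-\operatorname{tr}_\Pi D^2u\le-k.$$
So $f_1$ multiplies $k$-volumes by at most $e^{-kt}$ at points of the balls.

Since $f_1(B(x_i,r_i))\subset B(f_1(x_i),r_i)$, we can repeat the construction with the new centres and the same radii. After $N$ steps we get a $1$-Lipschitz composition $f$ with displacement at most $CL\delta$. On the original balls, the singular values $1\ge s_1\ge\dots\ge s_n$ of $Df$ satisfy $s_1\cdots s_k\le e^{-kL}$. Thus $s_k\le e^{-L}$, which gives the bound on $\|Df\|_1$. ∎

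## 5. The structure of the limit

Let $\Theta(x)=\limsup_{r\to0}r^{-k}\mu(B_r(x))$.

**Proposition 6.** *At $\sigma$-almost every point,*
$$\frac{d\sigma}{d\mu}\,\big(\|K\|_1-(k-1)\big)\le C\,\Theta^{1/(2n)}.\tag{13}$$

*Proof.* Use normal coordinates at $x_0\in\operatorname{spt}\mu$. Let $\psi$ be a cutoff equal to one on $B_\rho$ and supported in $B_{2\rho}$, with $|d\psi|\le2/\rho$. Define $\eta$ by $\eta^2=\rho^{-k}\mu(B_{4\rho})$. We claim that
$$\Big\|\int\psi\,dS\Big\|_1\le(k-1)\int\psi\,d\sigma+C\big(\eta^{1/n}+\kappa(\rho)\big)\mu(B_{4\rho}),\tag{14}$$
where $\kappa(\rho)\to0$ bounds the deviation of $g$ from the Euclidean metric. This is trivial if $\eta>\eta_1$, so assume $\eta\le\eta_1$.

Every point of $Z_\varepsilon$ is the centre of a ball of radius $r\in[\varepsilon,\rho]$ with energy greater than $\eta r^k$. By Vitali's lemma, $Z_\varepsilon$ is covered by finitely many Euclidean balls with
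$$\sum r_i^k\le C\eta^{-1}\mu_\varepsilon(B_{3\rho})\le C\eta\rho^k.$$
Apply Lemma 5 with $L=|\log\eta|$. The resulting $1$-Lipschitz map $f=f_\varepsilon$ satisfies
$$|f-\mathrm{id}|\le C\rho\,\eta^{1/k}|\log\eta|\le C\rho\,\eta^{1/n},\qquad\|Df\|_1\le k-1+n\eta\ \text{ on }Z_\varepsilon.$$

Fix $J\in O(n)$ and put $X=\psi J(f-\mathrm{id})$. These vector fields are bounded in $C^1$ uniformly in $\varepsilon$. So (8) and $\operatorname{div}(T_\varepsilon-T_h)=0$ give $\int\operatorname{tr}(S_\varepsilon\nabla X)\to0$. Since $|\nabla X-\psi J(Df-I)|\le C\eta^{1/n}$, it follows that
$$\int\psi\operatorname{tr}(S_\varepsilon J)\le(1+C\kappa)\int\psi\,\tilde e_\varepsilon\|Df\|_1+C\eta^{1/n}\int_{B_{2\rho}}\tilde e_\varepsilon+o(1).$$
On $Z_\varepsilon$ use the bound on $\|Df\|_1$ above. On $G_\varepsilon$ use $\|Df\|_1\le n$ and Proposition 4. Letting $\varepsilon\to0$ and maximizing over $J$ proves (14).

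For $\mu$-almost every $x_0$ we have $\liminf\rho^{-n}\mu(B_\rho)>0$. Hence $\mu(B_{4\rho})\le4^{n+1}\mu(B_\rho)$ along some sequence $\rho\to0$. Divide (14) by $\int\psi\,d\mu$ and pass to the limit along this sequence, at a Lebesgue point of $dS/d\mu$ and $d\sigma/d\mu$. This gives (13). ∎

We use the following theorem of Arroyo-Rabasa, De Philippis, Hirsch and Rindler [ADHR, Theorem 1.3 and Section 3]. Here $\mathcal I^\ell\ll\mathcal H^\ell$ is the integral-geometric measure.

> Let $S$ be a matrix-valued measure whose divergence is a measure. If $\mathcal I^\ell(E)=0$, then $dS/d|S|$ has rank less than $\ell$ at $|S|$-almost every point of $E$.

It applies to our $S$ in any coordinate chart.

**Proof of Theorem 1, parts 1–3.** Pointwise statements below hold $\sigma$-almost everywhere.

On $\{\Theta=0\}$, (9) and (13) give
$$\|K\|_1\le k-1\le k-1+\beta=\operatorname{tr}K.$$
Hence $K\ge0$ and $\beta=0$ on this set.

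The set $\{\Theta>0\}$ has $\sigma$-finite $\mathcal H^k$ measure, so it is $\mathcal I^{k+1}$-null. On it, $K$ therefore has $n-k$ zero eigenvalues. The remaining $k$ eigenvalues are at most one and sum to $k-1+\beta$, so each lies in $[\beta,1]$.

Thus $0\le K\le I$ and $\beta\le1$ in both cases. Moreover, $K$ has rank exactly $k$ wherever $\beta>0$.

It follows that $\nu$ vanishes on $\mathcal I^k$-null sets. By the Besicovitch–Federer projection theorem, the purely unrectifiable part of $\{\Theta>0\}$ is such a set. Consequently $\nu=\theta\,\mathcal H^k\llcorner\Sigma$ for a countably $k$-rectifiable set $\Sigma$. Let $V$ be the associated rectifiable varifold.

At $\nu$-almost every $x$, the blow-up of $S$ is a positive multiple of $K(x)\,\mathcal H^k\llcorner T_x\Sigma$. It is divergence free, so $K(x)$ annihilates normal vectors. Hence the range of $K(x)$ is $T_x\Sigma$. Let $\Pi$ be the orthogonal projection onto it.

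The eigenvalue bounds give $0\le K-\beta\Pi\le(1-\beta)I$ and $\operatorname{tr}(K-\beta\Pi)=(k-1)(1-\beta)$. Therefore
$$K=\beta\Pi+(1-\beta)Q,\qquad0\le Q\le I,\qquad\operatorname{tr}Q=k-1.$$
The vertices of the polytope $\{s\in[0,1]^n:\sum s_i=k-1\}$ have entries in $\{0,1\}$. After diagonalizing measurably, we can therefore write $Q$ as an average of orthogonal projections of rank $k-1$. This defines a $(k-1)$-varifold $W$ with weight $(1-\beta)\sigma$.

Now $\sigma=\|V\|+\|W\|$, and for every compactly supported vector field $X$,
$$\delta V(X)+\delta W(X)=\int\operatorname{tr}(K\nabla X)\,d\sigma=0.$$
This proves parts 1 and 2.

If $W=0$, then $K=\Pi$ and $d\sigma/d\mu=1$ at $\nu$-almost every point. So (13) reads $1\le C\Theta^{1/(2n)}$, which proves part 3. ∎

**Proof of Corollary 2.** A $0$-varifold has zero first variation, which gives (a). In (b), formula (2) forces $W=0$ and $h=0$.

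For (c), put $E(\varepsilon)=\int_Me_\varepsilon$ and $D(\varepsilon)=\int_M\xi_\varepsilon$. By criticality, only the explicit dependence on $\varepsilon$ contributes to $E'$. Thus
$$\varepsilon E'(\varepsilon)=\int_M\big(e^F-e^\Phi-(3-a)e^P\big)\ge D(\varepsilon),$$
and so $\int_\varepsilon^{\varepsilon_0}D(t)\,dt/t\le E(\varepsilon_0)$. Applying (2) to arbitrary subsequences gives $\liminf_{\varepsilon\to0}D\ge0$. Together these imply
$$\frac1{|\log\varepsilon|}\int_\varepsilon^{\varepsilon_0}|D(t)|\,\frac{dt}t\to0.$$
Hence $D\to0$ outside a set of logarithmic density zero. ∎

## 6. Integrality

We prove part 4 of Theorem 1 by slicing, following the scheme of [HT, PS]. We use two published results.

- **Allard's strong constancy lemma** [Al]. Suppose $E_j\ge0$ is bounded in $L^1_{\rm loc}$ and $\nabla E_j=\operatorname{div}X_j+Y_j$, with $X_j,Y_j\to0$ in $L^1_{\rm loc}$. Then $(E_j)$ is precompact in $L^1_{\rm loc}$.
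- **Taubes' stability theorem** [Ta]. A stable finite-energy solution on $\mathbb R^3$ with $\lambda=0$ solves the Bogomolny equation. If $\varepsilon=1$ and $|\Phi|\to1$ at infinity, its energy therefore lies in $4\pi\mathbb Z$ [JT].

**Blow-up.** The index is bounded, so all but finitely many points have a neighbourhood on which a subsequence is stable. Fix such a point at which $V$ has a tangent plane, with multiplicity $\theta$. Fix also $\eta\le\eta_1$.

Rescale $B_\rho$ to unit size, and let $\rho\to0$ with $\varepsilon\to0$ sufficiently fast. We obtain stable solutions with parameters $\varepsilon_j\to0$, for metrics converging to the flat one on $\mathbb R^k_y\times\mathbb R^3_z$. They satisfy $w_j\to0$ in $L^1_{\rm loc}$ and
$$e_j\rightharpoonup\theta\,\mathcal H^k\llcorner\mathbb R^k,\qquad T_j\rightharpoonup\theta\,\Pi\,\mathcal H^k\llcorner\mathbb R^k,\qquad\int_{G_j}e_j\le C\theta\eta^{1/n}.$$
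Here $G_j,Z_j\subset B_2$ are defined with $\rho=1$. The last bound is Proposition 4, since the contribution of $h$ scales away.

**Choice of a slice.** The tangential energy
$$t_j=\sum_{a\le k}\big(\varepsilon_j^{-1}|\nabla_a\Phi|^2+\varepsilon_j|\iota_aF|^2\big)=\tfrac12\sum_{a\le k}\big(e_jg_{aa}-(T_j)_{aa}\big)$$
is nonnegative and tends weakly to zero, so it tends to zero in $L^1_{\rm loc}$. By Cauchy–Schwarz, $(T_j)_{ai}-e_j\delta_{ai}\to0$ in $L^1_{\rm loc}$ for $a\le k$ and all $i$.

Put $E_j(y)=\int_{|z|<4}e_j\,dz$. Integrating $\operatorname{div}T_j=0$ against a cutoff in $z$ verifies the hypothesis of Allard's lemma. Hence $E_j\to\theta$ in $L^1_{\rm loc}$.

By the weak maximal inequality and Chebyshev's inequality, we can choose $|y_j|<1$ such that
$$\sup_{r\le2}\ r^{-k}\int_{B_r(y_j)}\Big(|E_j-\theta|+\int_{|z|<4}t_j\,dz\Big)dy\to0\tag{15}$$
and
$$\int_{\{|z|<4:\ (y_j,z)\notin Z_j\}}e_j(y_j,z)\,dz\le C\theta\eta^{1/n}.\tag{16}$$
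In particular $E_j(y_j)\to\theta$. For fixed $L,c>0$ and large $j$, (15) also gives
$$\mu_j(B_r(y,z))\le C\theta r^k\qquad\text{for }|y-y_j|\le L\varepsilon_j,\quad|z|\le\tfrac52,\quad c\varepsilon_j\le r\le1.\tag{17}$$

**Bubbles.** Let $x\in Z_j$ lie on the slice $\{y=y_j\}$. By (17), a radius violating the definition of $G_j$ is at most $R\varepsilon_j$, where $R=(C\theta/\eta)^2$. Thus $\mu_j(B_{R\varepsilon_j}(x))\ge\eta\varepsilon_j^k$. By (15), only boundedly many such balls can be disjoint.

Pass to a subsequence and merge nearby balls. The slice of $Z_j$ is then covered by a fixed number of balls of radius $O(\varepsilon_j)$, whose centres are at mutual distances $\gg\varepsilon_j$.

Rescale by $\varepsilon_j$ about each centre. By (17) and (6), used with $r=c\varepsilon_j$ and $c$ small, the rescaled $q$ is uniformly bounded. Uhlenbeck compactness and elliptic regularity give a smooth limit on $\mathbb R^n$. It is a stable solution with $\lambda=0$.

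By (15), this limit has $\nabla_a\Phi=0$ and $\iota_aF=0$ for $a\le k$. So it is the pullback of a finite-energy solution on $\mathbb R^3$. That solution is stable, as one sees by multiplying variations by slowly varying cutoffs in $y$. By (11) and (17), for every $L\ge1$ the limit satisfies
$$w(x)\le C\int_{B_L(x)}|x-x'|^{2-n}q(x')\,dx'+C\theta/L.$$
Hence $|\Phi|\to1$ as $|z|\to\infty$. By Taubes' theorem, each bubble has energy in $4\pi\mathbb Z$.

The bubble energies sum to at most $\theta$. By (16), they sum to at least $\theta-C\theta\eta^{1/n}$. Since $\eta$ is arbitrary, $\theta\in4\pi\mathbb Z$. ∎

## 7. Proof of Theorem 3

Auxiliary notation in this section is independent of the earlier sections. It suffices to prove (a) and (b) for $n=5$, and (c) for $n=4$. Taking products with Euclidean space preserves the estimates, and it preserves minimality by slicing.

### 7.1. Reduction to Hermitian Yang–Mills connections

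Write $(z,v,t)\in\mathbb C^2\times\mathbb R$, and let $\Omega$ be the ball of radius $2$. Add a real variable $s$, so that $(z,v,t+is)$ are coordinates on $\mathbb C^3$. The Kähler form is $\omega=\omega_1+dt\wedge ds$, where $\omega_1$ is that of $\mathbb C^2$. Integrals in $s$ are over $\mathbb R/\mathbb Z$.

A pair $(\Psi,A)$ on $\Omega$ corresponds to the $s$-invariant connection $A+\Psi\,ds$, with curvature $\mathbb F=F+d_A\Psi\wedge ds$. For $\Phi=\varepsilon\Psi$ we have $e_\varepsilon=\varepsilon|\mathbb F|^2$. Put
$$c(\mathbb F)=\tfrac12\operatorname{tr}(\mathbb F\wedge\mathbb F)=-\langle F\wedge F\rangle-2\langle d_A\Psi\wedge F\rangle\wedge ds.$$

One has $|\mathbb F|^2\mathrm{vol}\ge c(\mathbb F)\wedge\omega$. Equality holds exactly for Hermitian Yang–Mills (HYM) connections, that is, when $\mathbb F^{0,2}=0$ and $\Lambda\mathbb F=0$. By Chern–Weil theory, HYM pairs therefore minimize energy under compactly supported perturbations, and so they solve (1). They satisfy
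$$|\mathbb F|^2\mathrm{vol}=c(\mathbb F)\wedge\omega,\qquad2|d_A\Psi|^2\mathrm{vol}=c(\mathbb F)\wedge\omega_1.\tag{18}$$
The second identity follows from the first, because $|\iota_{\partial_t}\mathbb F|=|\iota_{\partial_s}\mathbb F|$ and
$$c(\mathbb F)\wedge dt\wedge ds=\big(|F|_{\mathbb C^2}|^2-|\nabla_t\Psi|^2\big)\mathrm{vol}.$$

**Lemma 7.** *Let $H_0$ be an $s$-invariant unimodular Hermitian metric on an $s$-invariant holomorphic $SL(2,\mathbb C)$ bundle over $\overline\Omega\times\mathbb R$. Let $\Psi_0$ and $\mathbb F_0$ be the Higgs field and curvature of its Chern connection. Suppose*
$$|\Psi_0|\le m,\qquad\sup_x\int_\Omega|x-x'|^{-3}|\Lambda\mathbb F_0|\,dx'\le K,$$
*and put $\alpha^2=\int_\Omega|\Lambda\mathbb F_0|$. Then there is an $s$-invariant HYM connection with*
$$\big\||\Psi|-|\Psi_0|\big\|_{L^2(\Omega)}\le C_K\alpha,\qquad\sup_{B_1}|\Psi|\le m+C_K\alpha.$$
*Moreover, for every $s$-invariant two-form $\beta$ compactly supported over $\Omega$,*
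$$\Big|\int\big(c(\mathbb F)-c(\mathbb F_0)\big)\wedge\beta\Big|\le C_{K,\beta}\,\alpha\,\big(\alpha+\|\mathbb F_0\|_{L^2}\big).\tag{19}$$

*Proof.* Donaldson [Do, Theorem 1] proved that the Dirichlet problem for $\Lambda\mathbb F_H=0$ is uniquely solvable on every holomorphic bundle over a compact Kähler manifold with nonempty boundary. Apply this on $\overline\Omega\times\mathbb R/\mathbb Z$ with boundary value $H_0$. By uniqueness, $H$ is $s$-invariant and unimodular.

Put $\gamma=H_0^{-1}H$. The two Chern connections differ by $a=\gamma^{-1}\partial_0\gamma$. The standard identities [Si, Lemma 3.1] give
$$\Delta\log\operatorname{tr}\gamma\ge-C|\Lambda\mathbb F_0|,\qquad\Delta\operatorname{tr}\gamma\ge c\,|\gamma^{-1/2}\partial_0\gamma|^2-C|\Lambda\mathbb F_0|\operatorname{tr}\gamma.$$
The first inequality yields $2\le\operatorname{tr}\gamma\le C_K$, so the two metrics are uniformly equivalent. The function $\operatorname{tr}\gamma$ equals its minimum on $\partial\Omega$, so its outward derivative is nonpositive. Integrating the second inequality therefore gives $\|a\|_{L^2}\le C_K\alpha$.

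We have $\Psi-\Psi_0=a(\partial_s)$. The eigenvalues of $\Psi$ and $\Psi_0$ are $\pm i|\Psi|$ and $\pm i|\Psi_0|$, and $\Psi_0$ is normal for $H_0$. Hence $\big||\Psi|-|\Psi_0|\big|\le C|a|$. The supremum bound follows because $(|\Psi|-m)_+$ is subharmonic.

Finally, $\mathbb F-\mathbb F_0=\bar\partial a$, so the Bianchi identity gives
$$c(\mathbb F)-c(\mathbb F_0)=\tfrac12\bar\partial\operatorname{tr}\big(a\wedge(\mathbb F+\mathbb F_0)\big).$$
Pair this with $\psi^2\omega$, where $\psi$ is a cutoff, and use (18). This gives $\|\psi\mathbb F\|_{L^2}\le C_{K,\psi}(\alpha+\|\mathbb F_0\|_{L^2})$. Pairing the same identity with $\beta$ then proves (19). ∎

### 7.2. The BPS monopole in a holomorphic frame

On $\mathbb C_z\times\mathbb R_\tau$, put $\varrho=|z|^2$ and $r^2=\varrho+\tau^2$. Define
$$\phi=\frac{\sinh r}r,\qquad p_\pm=e^{\mp\tau}(\cosh r\pm\tau\phi),\qquad G=\frac1\phi\begin{pmatrix}p_+&1\\1&p_-\end{pmatrix}.$$
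Then $p_\pm>0$ and $p_+p_--1=\varrho\phi^2$, so $\det G=\varrho$. Away from $z=0$, the HYM equation on $\mathbb C^2$ for this metric is
$$\mathcal N:=4\partial_\varrho(\varrho\,G^{-1}G_\varrho)+\partial_\tau(G^{-1}G_\tau)=0.$$

We verify it. The $(2,1)$ entry of $G^{-1}dG$ is $-dp_+/(\varrho\phi^2)$, and direct differentiation gives
$$\frac{\partial_\varrho p_+}{\phi^2}=-\frac12\,\partial_\tau\frac{e^{-\tau}}\phi,\qquad\frac{\partial_\tau p_+}{\varrho\phi^2}=2\,\partial_\varrho\frac{e^{-\tau}}\phi.$$
Hence $\mathcal N_{21}=0$, and $\mathcal N_{12}=0$ by symmetry. Also $\operatorname{tr}\mathcal N=0$, and $G\mathcal N$ is symmetric. Since $G_{12}\ne0$, these facts force $\mathcal N=0$.

The Higgs field is
$$\frac i2G^{-1}G_\tau=\frac{i\phi'}{2r\phi^2}\begin{pmatrix}-\cosh r&-e^\tau\\e^{-\tau}&\cosh r\end{pmatrix},$$
which has length $\frac12(\coth r-1/r)$. This is the Prasad–Sommerfield monopole of mass $\frac12$. Its energy density $e_*=\Delta|\Psi|^2$ has integral $2\pi$.

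For $b\ge1$, set
$$H(z,\tau,b)=b^{-1}N^*G(bz,\tau)N,\qquad N=\begin{pmatrix}1&-1/z\\0&1/z\end{pmatrix}.$$
From now on $r^2=b^2|z|^2+\tau^2$. We have
$$\det H=1,\qquad H_{11}=\frac{p_+}{b\phi},\qquad H_{12}=\frac{1-p_+}{zb\phi}.$$
The function $p_+$ is smooth in $|z|^2$ and equals one at $z=0$. So $H$ is a smooth Hermitian metric across $z=0$.

**Lemma 8.** *Let $\Xi=H^{-1}\partial_bH$. For bounded $b$, in the norm defined by $H$,*
$$|\Xi|+|\partial_b\Xi|\le C,\qquad|\partial_\tau\Xi|+|\partial_{\bar z}\Xi|\le C/(1+r).$$

*Proof.* Only large $r$ matters. These norms are unchanged by changes of frame depending holomorphically on $z$. By the symmetry of $G$ under $\tau\mapsto-\tau$, we may therefore assume $\tau\ge0$.

Use the frame $N$ when $|z|\le1$, and the frame $\operatorname{diag}(1,1/z)$ when $|z|\ge1$. In either frame the metric is $DBD$, where
$$D=e^{\ell\sigma_3/2},\qquad B=\begin{pmatrix}1&\beta\\\bar\beta&1+|\beta|^2\end{pmatrix},\qquad\ell=-\tau+\log\frac{r\coth r+\tau}b,$$
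and $\sigma_3=\operatorname{diag}(1,-1)$. The entry $\beta$ is $(1-p_+)/(zb\phi)$ in the first frame and $1/(zb\phi)$ in the second.

For $|z|\le1$ and $\tau\ge0$, the function $(1-p_+)/z$ has bounded derivatives. So in both cases $B=I+O(e^{-r/2})$, together with two derivatives. Consequently
$$D\Xi D^{-1}=\tfrac12\ell_b(B^{-1}\sigma_3B+\sigma_3)+B^{-1}B_b=\ell_b\sigma_3+O(e^{-r/2}),$$
together with one derivative. For $\partial=\partial_b,\partial_\tau,\partial_{\bar z}$, it follows that
$$D(\partial\Xi)D^{-1}=(\partial\ell_b)\sigma_3+O(e^{-r/2}).$$
Up to exponentially small terms, $\ell_b=\partial_b\log((r+\tau)/b)$. On $\{\tau\ge0\}\setminus\{0\}$ this function is smooth and homogeneous of degree zero in $(z,\tau)$. The estimates follow. ∎

### 7.3. Proof of (a)

Write $u=\operatorname{Re}g(v)$ with $g$ holomorphic, so that $b=\sqrt{1+|g'|^2}$. Put $\xi=t+is-g(v)$ and $\tau=\operatorname{Re}\xi$. Then $\Gamma=\{z=\tau=0\}$. For large $m$, define
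$$H_0(z,v,t)=H(2mz,\,2m\tau,\,b(v)).$$
Its Higgs field has length $m\coth(2mr)-1/(2r)$, so $0\le m-|\Psi_0|\le1/(2r)$.

Expand $\mathbb F_0=\bar\partial(H_0^{-1}\partial H_0)$, and let $\mathbb F_1$ collect the terms without derivatives of $b$. Since $u$ is harmonic, $\bar\partial\partial\tau=0$. So at each point, $\mathbb F_1$ is the pullback of the model curvature by $(2mbz,2m\xi)$, with $b$ frozen. The forms $b\,dz$ and $d\xi$ are orthogonal and have equal length. Therefore
$$\Lambda\mathbb F_1=0,\qquad\|\mathbb F_1\|_{L^2}^2\le Cm,\qquad c(\mathbb F_1)=(2m)^4b^2e_*(2mbz,2m\tau)\,\omega_z\wedge\omega_\xi,$$
where $\omega_z=\frac i2dz\wedge d\bar z$ and $\omega_\xi=\frac i2d\xi\wedge d\bar\xi$.

The remaining terms of $\mathbb F_0$ are bounded multiples of $\Xi$, $\partial_b\Xi$, $m\partial_\tau\Xi$, $m\partial_{\bar z}\Xi$ and their adjoints. Here we use that $\partial_b(H^{-1}H_\tau)$ and $\partial_b(H^{-1}H_z)$ are the $H$-adjoints of $\partial_\tau\Xi$ and $\partial_{\bar z}\Xi$. Lemma 8 gives
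$$|\mathbb F_0-\mathbb F_1|\le C/r\quad\text{on }\Omega.$$

Since $\Gamma$ has codimension three, $1/r\in L^p(\Omega)$ for every $p<3$. Hölder's inequality with $\frac52<p<3$ shows that Lemma 7 applies, with $K$ and $\alpha$ bounded independently of $m$.

Put $\varepsilon=1/(m+C_K\alpha)$ and $\Phi=\varepsilon\Psi$. On the unit ball, $|\Phi|\le1$ and $\int(1-|\Phi|)^2\le C\varepsilon^2$. By (19) and the bound on $\mathbb F_0-\mathbb F_1$, we have $c(\mathbb F)-c(\mathbb F_1)=O(\sqrt m)$ as distributions. Hence
$$\varepsilon\,c(\mathbb F)\rightharpoonup4\pi\,\delta(z)\delta(\tau)\,\omega_z\wedge\omega_\xi.$$

Wedging $\omega_z\wedge\omega_\xi$ with $\omega$ gives $b^2\,\mathrm{vol}$, and wedging it with $\omega_1$ gives $\mathrm{vol}$. Also $\delta(z)\delta(\tau)=b^{-1}\mathcal H^2\llcorner\Gamma$. So (18) yields
$$e_\varepsilon\rightharpoonup4\pi b\,\mathcal H^2\llcorner\Gamma,\qquad2e^\Phi\rightharpoonup4\pi b^{-1}\mathcal H^2\llcorner\Gamma.$$
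The $ds$ component of the same limit shows that the charge current is $\pm[\![\Gamma]\!]$.

It remains to check the monopole equations. Complete $\omega_1$ to the standard hyperkähler triple $\omega_1,\omega_2,\omega_3$. The HYM equations give
$$F\wedge\omega_1=\pm*_5d_A\Psi,\qquad F\wedge\omega_2\wedge dt=F\wedge\omega_3\wedge dt=0.$$
Pull back to $\mathbb R^6$ or $\mathbb R^7$, with extra coordinates $t_2,t_3$. Then $F\wedge\Theta=\pm*d_A\Psi$ for the special Lagrangian form
$$\Theta=\omega_1\wedge dt_2+\omega_2\wedge dt$$
and for the coassociative form
$$\Theta=\tfrac12\omega_1^2-\omega_1\wedge dt_2\wedge dt_3-\omega_2\wedge dt_3\wedge dt-\omega_3\wedge dt\wedge dt_2.$$
In the first case we also have $F\wedge(\omega_3+dt\wedge dt_2)^2=0$. After changing the sign of $\Psi$ if necessary, these are the Calabi–Yau and $G_2$ monopole equations. ∎

### 7.4. Proof of (b)

Fix $m$ and distinct points $x_1,\dots,x_N$ in the closed unit ball of $\mathbb C^2$. Let $A_\rho$ be the anti-self-dual 't Hooft instanton with potential $1+\sum\rho^2|x-x_i|^{-2}$. As $\rho\to0$, its energy density converges to $4\pi^2\sum\delta_{x_i}$. In the singular gauge, $A_\rho\to0$ smoothly away from the $x_i$. Pull its holomorphic bundle back to $\mathbb C^3$.

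Let $\chi:\mathbb C^2\to[0,1]$ vanish on $\bigcup B_\delta(x_i)$ and equal one outside $\bigcup B_{2\delta}(x_i)$, with $|\nabla^j\chi|\le C\delta^{-j}$. In the singular gauge define
$$H_0=\exp(2mt\chi\sigma_3).$$
Near each $x_i$ this is the original instanton metric, so it is smooth. Its Higgs field has length $m\chi$.

Over $\bigcup B_\delta(x_i)$, the curvature $\mathbb F_0$ is that of $A_\rho$. Elsewhere it converges uniformly, as $\rho\to0$, to $2m\,\bar\partial\partial(t\chi)\sigma_3$. This form is $O(\delta^{-2})$, and it is supported over annuli of volume $O(\delta^4)$.

Now let $\delta\to0$, with $\rho=\rho(\delta)$ sufficiently small. In Lemma 7, the quantities $K$ and $\|\mathbb F_0\|_{L^2}$ stay bounded, while $\alpha\to0$. Moreover,
$$(\bar\partial\partial(t\chi))^2=d\big(\partial(t\chi)\wedge\bar\partial\partial(t\chi)\big),$$
and the primitive has $L^1$ norm $O(\delta)$. So (19) gives $c(\mathbb F)\rightharpoonup4\pi^2\sum\delta_{x_i}\,\mathrm{vol}_{\mathbb C^2}$. By (18) and Lemma 7,
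$$|\mathbb F|^2\rightharpoonup4\pi^2\sum_i\delta_{x_i}\otimes\mathcal L^1,\qquad|d_A\Psi|^2\rightharpoonup0,\qquad\big\||\Psi|-m\big\|_{L^2}\to0.$$

We may assume that $\varsigma$ is supported in the closed unit ball. Let $m\to\infty$, and choose the points so that $4\pi^2m^{-1}\sum\delta_{x_i}\rightharpoonup\varsigma$. For each $m$, take $\delta$ sufficiently small and put $\varepsilon=1/(m+C_K\alpha)$. The resulting sequence has all the stated properties. ∎

### 7.5. Proof of (c)

Let $(\Psi_*,A_*)$ be the BPS monopole of mass $b/\varepsilon$ on $\mathbb R^3$. On $\mathbb R^3\times\mathbb R$ set
$$\Psi=b^{-1}\Psi_*,\qquad A=A_*+\sqrt{1-b^{-2}}\ \Psi_*\,dx_4.$$
This is a Euclidean version of the Julia–Zee dyon [JZ].

The connection $A+\Psi\,ds$ is the pullback of an instanton on a hyperplane of $\mathbb R^5$. Let $\beta$ be the suitably oriented unit conormal of that hyperplane. The inequality $|\mathbb F|^2\mathrm{vol}\ge c(\mathbb F)\wedge\beta$ holds for every connection, with equality for this one. So the pair is minimizing.

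For $\Phi=\varepsilon\Psi$ we have $0\le1-|\Phi|\le\varepsilon/(2r)$, where $r$ is the distance to the $x_4$-axis. The energy density is $\varepsilon(|F_{A_*}|^2+|d_{A_*}\Psi_*|^2)$. It concentrates on the axis, with energy $4\pi b$ per unit length. ∎
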